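\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\An}{\mathrm{An}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Minimal hypersurfaces with many free boundaries]{An existence theorem for embedded minimal hypersurfaces with many free boundary components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a Riemannian manifold of any dimension $n+1\geq 3$, and let $S$ be a compact, strictly mean convex component of $\partial M$. We prove that for every large $k$ there is a smooth, properly embedded free boundary minimal hypersurface in $M$ which is diffeomorphic to $S$ with $k$ balls removed. No symmetry or genericity is required, and nothing is assumed about the curvature of $M$ or the rest of $\partial M$. In particular, every strictly mean convex Riemannian 3-ball contains infinitely many free boundary minimal surfaces of genus zero. The hypersurfaces converge to $S$, and their boundaries equidistribute according to its mean curvature. The proof minimizes a truncated area functional for given positions of $k$ half-catenoidal necks, and then maximizes over the positions.
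\end{abstract}
\maketitle

\tableofcontents

\section{Background and motivation}

The subject of this paper is the existence of free boundary minimal hypersurfaces of prescribed topology. Manifolds and metrics are $C^\infty$ up to the boundary, and $n\geq2$.

\begin{question}
Does a compact Riemannian manifold $(M^{n+1},g)$ with boundary contain a smooth, properly embedded minimal hypersurface with \emph{non-empty} boundary which meets $\partial M$ orthogonally? If so, which topological types occur?
\end{question}

Here a compact embedded hypersurface $\Sigma$ is \emph{properly embedded} if $\Sigma\cap\partial M=\partial\Sigma$ and the intersection is transversal. Let $\mathbf H$ be its mean curvature vector and $\nu$ its outer conormal. The first variation of area along a vector field $Y$ is
\begin{equation}\label{first}
\int_\Sigma \dv_\Sigma Y=-\int_\Sigma\langle \mathbf H,Y\rangle+\int_{\partial\Sigma}\langle \nu,Y\rangle .
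\end{equation}
This vanishes for all $Y$ tangent to $\partial M$ exactly when $\mathbf H=0$ and $\nu\perp\partial M$. We then call $\Sigma$ a \emph{free boundary solution}.

M. Gr\"uter and J. Jost \cite{GJ} found an embedded disk-type solution in every strictly convex domain of $\R^3$. M. Li \cite{Li} took up the problem for arbitrary compact 3-manifolds. His main theorem asserts that $M$ contains either a free boundary solution with boundary or a closed minimal surface, with genus bounded in terms of the filling genus of $M$. It is stated without convexity assumptions. However, Li and X. Zhou \cite[\S1.1]{LZ} later pointed out that the proof only covers situations in which properness is not lost in the limit, as when $\partial M$ is strictly mean convex.

Min-max theory has since advanced considerably. For $n\leq 6$, Li and Zhou \cite{LZ} produced a smooth solution in every $M$, and Z. Wang \cite{W1} produced infinitely many. These hypersurfaces may be closed, they may touch $\partial M$ at interior points, and their topology is not determined. For generic metrics one obtains properness \cite{SWZ} and non-empty boundary \cite{W2}. For $n\geq7$, C. Bellettini, Li, D. Parise and L. Sarnataro \cite{BLPS} recently obtained one solution, which may have a singular set of dimension $n-7$.

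Results which prescribe the topology in general metrics concern disks and annuli. Sarnataro, D. Stryker, Wang and Zhou \cite{SSWZ} showed that every strictly mean convex 3-ball contains a disk-type solution. If the Ricci curvature is nonnegative and the boundary is strictly convex, there are three disks \cite{SSWZ} and three annuli \cite{KoS}; see \cite{HK,MNS} for earlier results. Much more is known in the round ball of $\R^3$. There, M. Karpukhin and D. Stern \cite{KS} discovered that the genus zero Steklov extremals of A. Fraser and R. Schoen \cite{FS} converge to the boundary sphere as the number of boundary components grows. N. Kapouleas and J. Zou \cite{KZ} glued other examples close to the sphere. These arguments rely on the Steklov characterization or on the symmetry of the ball.

We show that such families exist near every strictly mean convex boundary component, in every dimension. The mean curvature $H$ of $\partial M$ is the sum of the principal curvatures, with $H>0$ for Euclidean balls.

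\begin{theorem}\label{main}
Let $(M^{n+1},g)$, $n\geq2$, be a Riemannian manifold, and let $S$ be a compact component of $\partial M$ on which $H>0$. There is $k_0$ such that for every $k\geq k_0$, $M$ contains a smooth, compact, properly embedded minimal hypersurface $\Sigma_k$ with the following properties:
\begin{itemize}
\item[(i)] $\partial\Sigma_k\subset S$, and $\Sigma_k$ meets $S$ orthogonally along $\partial\Sigma_k$;
\item[(ii)] $\Sigma_k$ is diffeomorphic to $S$ with $k$ disjoint balls removed.
\end{itemize}
\end{theorem}

The construction also describes the hypersurfaces. Let $\omega=|\mathbb S^{n-1}|$, and define $\ep=\ep(k)$ by
\begin{equation}\label{eps}
k\,\omega\,\ep^{n-1}=\int_S H .
\end{equation}

\begin{theorem}\label{shape}
As $k\to\infty$, the hypersurfaces $\Sigma_k$ converge to $S$ as varifolds, with multiplicity one. Near each boundary component, $\Sigma_k$ dilated by $\ep^{-1}$ converges smoothly to the half-catenoid of waist radius one. The area measures of $\partial\Sigma_k$ converge weakly to $H\,d\mathcal H^n|_S$.
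\end{theorem}

\begin{corollary}\label{cor}
Let $M$ be a smooth compact domain in $\R^{n+1}$, or in any Riemannian manifold, with a strictly mean convex boundary component diffeomorphic to $\mathbb S^n$. Then $M$ contains a smooth free boundary solution diffeomorphic to $\mathbb S^n$ minus $k$ balls for every large $k$. For $n=2$, these are infinitely many orientable surfaces of genus zero.
\end{corollary}

Thus, as soon as one boundary component is strictly mean convex, the closed alternative in \cite[Theorem 1.1]{Li} and the M\"obius alternative in \cite[Corollary 1.3]{Li} (for a spherical component) can be dropped. One surface is replaced by infinitely many of known topology, and there is no restriction on the dimension. To our knowledge, for $n\geq 7$ even the existence of one smooth solution in a general strictly convex body is new. We do not settle Question 1 when no boundary component is strictly mean convex. In fact $H\geq0$ is necessary for solutions to converge to $S$ (Proposition \ref{nec}).

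The closest earlier work in method is that of A. Chu and Stern \cite{CS}. Building on the gluing theory of Kapouleas and P. McGrath \cite{KM}, they double index one minimal surfaces in generic closed 3-manifolds by placing catenoidal necks at minimizers of a Coulomb-type energy. They mention the free boundary and higher dimensional settings as future directions. The idea of placing the necks so that the area is as large as possible is theirs. They need genericity to make the critical points of an approximate energy nondegenerate. We maximize an exact reduced area instead, so nondegeneracy plays no role. The reduction is of the saddle point type of Amann and Zehnder \cite{AZ}. To separate the necks we move one of them to the best available location, adapting an argument for Coulomb gases which goes back to E. Lieb (see \cite{RS}).

The paper is arranged as follows. Section 2 discusses the half-catenoid and the role of mean convexity. Section 3 defines the truncated area. Section 4 sets up the max-min problem and reduces the theorems to two propositions. Section 5 contains estimates for arbitrary positions of the necks, and section 6 treats maximizing positions. In section 7 we remove the truncation and verify the free boundary condition. Two technical lemmas are proved in the appendices.

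\section{An example}

The model for our construction is the half-catenoid
\[
\cC=\{(z,t)\in\R^n\times[0,\infty): t=f(\rho),\ \rho=|z|\geq1\},\qquad f(\rho)=\int_1^\rho\frac{ds}{\sqrt{s^{2n-2}-1}} .
\]
It is minimal and meets $\{t=0\}$ orthogonally along its \emph{waist} $\{\rho=1\}$. Since $f'/\sqrt{1+f'^2}=\rho^{1-n}$, its vertical flux is $\omega$.

The following heuristic is not used in the proofs. A small graph over $S$ is minimal, to leading order, when $\Delta u=-H$. This has no solution on the closed manifold $S$, but a half-catenoid of waist $\ep$ acts as a sink of strength $\omega\ep^{n-1}$, which leads to \eqref{eps}. The area should be minimized over the shape of the graph and maximized over the radius of each neck. The sinks repel each other, and the area is largest when they are spread out. The difficulty is that their number tends to infinity, while the energy which locates one neck is a tiny fraction of the total. We will therefore only compare configurations which differ in a single neck.

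The sign of $H$ matters, as the next observation shows.

\begin{proposition}\label{nec}
If free boundary solutions $\Sigma_k$ converge as varifolds to a compact component $S$ of $\partial M$, then the area measures of $\partial\Sigma_k\cap S$ converge weakly to $H\,d\mathcal H^n|_S$. In particular $H\geq0$ on $S$.
\end{proposition}

\begin{proof}
Take $Y=\psi\nabla\dist(\cdot,S)$ in \eqref{first}, with $\psi$ supported near $S$. The right side is $-\int_{\partial\Sigma_k\cap S}\psi$. The left side tends to $\int_S\dv_SY=-\int_SH\psi$.
\end{proof}

\section{Definitions and preliminaries}

\subsection{Scales and conventions}

Let $k$ be large and let $\ep$ be given by \eqref{eps}. We dilate the metric by $\ep^{-1}$ and write $S_\ep$ for the dilated $S$. Put
\[
\La=\ep^{-1/(2n-1)},\qquad D=\ep^{-1/n}=\La^{2-1/n},\qquad A=(\log\ep)^2 .
\]
The necks will be at least $\La$ apart, and $D$ is their average spacing. Note that $\ep\La^2\leq\ep\La^n=\La^{1-n}$ and $\ep^2D^2\leq\ep$. Set
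\[
(\Gamma(\rho),\gamma,\gamma_0)=\begin{cases}(\log\rho,\ \log\La,\ \log\La)& n=2,\\ (\rho^{2-n}/(2-n),\ \La^{2-n},\ 1)& n\geq3.\end{cases}
\]
Constants $c,C>0$, including those implicit in $\lesssim$ and $\asymp$, do not depend on $k$ or on the positions of the necks. The symbol $o(\cdot)$ refers to $k\to\infty$ and is uniform in the same sense. We write $O^*(b)$ for $O(A^Cb)$. Thus $O^*(\La^{1-n})=o(\gamma)$.

Near a point $x\in S_\ep$ we use normal coordinates $z$, with $\rho=|z|$. In them the metric is $\delta_{ij}+O(\ep^2\rho^2)$. We write $B_r=B_r(x)$ and $\An(r,s)=\{r<\rho<s\}$. The Euclidean mean of $\xi$ over $\{\rho=r\}$ is $\bar\xi(x,r)$.

We use three standard facts.
\begin{itemize}
\item[(E1)] Solutions of $\dv(a\nabla w)=h+\dv \mathbf F$, with $a$ bounded, measurable and uniformly elliptic, satisfy the maximum principle, the local $L^\infty$ and H\"older estimates, and Harnack's inequality. On $B_r$ these hold up to an error $C(r^2\sup|h|+r\sup|\mathbf F|)$ \cite[Ch.~8]{GT}. We fix the H\"older exponent $\alpha\in(0,1)$.
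\item[(E2)] If $a^{ij}w_{ij}=h$ in $B_r$ and $a$ is uniformly close enough to the identity, then $|\nabla w(0)|\lesssim r^{-1}\osc w+r\sup|h|$. This follows by perturbation from the $W^{2,p}$ estimate \cite[Ch.~9]{GT}.
\item[(E3)] Consider a smooth Lagrangian which is uniformly convex in the gradient and has bounded derivatives of order $\geq2$ in the unknown and its gradient. Then $H^1$ solutions of its Euler--Lagrange equation with smooth conormal data are smooth up to the boundary. Their $C^l$ norms are locally bounded in terms of the $H^1$ norm and the data \cite{LU,Lie}.
\end{itemize}

\subsection{The truncated area of a graph}

In a collar of $S$ in the original metric, define $t$ by $\dist(\cdot,S)=t-\beta t^2$. Then $g=(1-2\beta t)^2dt^2+h_t$, and we extend this smoothly to small $t<0$. The area density of a graph with height $t$ and gradient $p$ has the form
\[
\sqrt{1+|p|^2}-Ht+\tfrac12\kappa(x) t^2+t\,G_1(x,t,p)[p,p]+t^3G_2(x,t),
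\]
where $G_1,G_2$ are smooth and $\kappa-2\beta H$ does not depend on $\beta$. Since $H>0$, we can fix $\beta$ so that $\kappa\geq1$.

Let $\chi$ be an even cutoff function, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Let $P$ be smooth, even and convex, with $P=0$ on $[-\frac12,\frac12]$ and $P''=1$ outside $(-1,1)$. For a small $\delta>0$ we define $L=L_0+W+T$ on $S_\ep$ by
\begin{align*}
L_0(p)&=\tfrac12|p|^2+\chi(|p|/\delta)\big(\sqrt{1+|p|^2}-1-\tfrac12|p|^2\big),\\
W(x,u)&=-\ep Hu+\tfrac12\ep^2\kappa u^2+\chi(u/A)\,\ep^3u^3G_2(x,\ep u)+\ep A\,P(u/A),\\
T(x,u,p)&=\chi(u/A)\,\chi(|p|/\delta)\,\ep u\,G_1(x,\ep u,p)[p,p].
\end{align*}
If $|u|\leq A/2$ and $|p|\leq\delta$, then $1+L$ is the true area density in the dilated metric. Writing $|p|_\delta=\min(|p|,\delta)$, we have
\begin{equation}\label{Lbounds}
|L_u|\lesssim\ep(1+|u|),\qquad |T|+|p||T_p|\lesssim\ep A|p|^2,\qquad |T_u|\lesssim\ep|p|_\delta^2 .
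\end{equation}
Moreover $L_{pp}=I+O(|p|_\delta^2+\ep A)$ and $L_{up}=O(\ep|p|_\delta)$. The term $T_{uu}$ is $O(\ep^2\delta^2)$ for $|u|\leq A$. For $|u|\geq A$ it is $O(\ep\delta^2/A)$, and there $P$ contributes $\ep/A$ to $W_{uu}$. The constants in these bounds do not depend on $\delta$. So for small $\delta$ and large $k$, the Hessian of $L$ in $(u,p)$ satisfies
\begin{equation}\label{convex}
D^2L[(s,\xi),(s,\xi)]\geq(1-C|p|_\delta^2-C\ep A)|\xi|^2+\tfrac12\ep^2s^2\geq\tfrac34|\xi|^2+\tfrac12\ep^2s^2 .
\end{equation}

The Euler--Lagrange equation $\dv L_p=L_u$ is of the type (E1), because $L_p(x,u,0)=0$. It can also be written as $L_{pp}:\nabla^2u=W_u+O(\ep|\nabla u|_\delta)$. We fix $\delta$ so small that (E2) applies and, for some $C_1$,
\begin{equation}\label{sign}
L_{pp}:\nabla^2u\leq-c\ep\ \text{ where }u\leq A/2,\qquad L_{pp}:\nabla^2u>0\ \text{ where }u\geq C_1A .
\end{equation}

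\subsection{The energy of a neck}

Let $\cC_r=\cC\cap\{\rho\leq r\}$ and $\theta=z/\rho$. Fix an $O(n)$-equivariant vector field $V$ transversal to $\cC$, equal to $-\theta$ near the waist and to $\partial_t$ for $\rho\geq2$. A small function $w$ on $\cC_r$ defines the hypersurface $\{p+w(p)V(p)\}$. Its inner boundary lies in $\{t=0\}$, and over $\rho\geq2$ it is the graph of $f+w$. Let $Q_r$ be the Hessian of its Euclidean area at $w=0$.

\begin{lemma}\label{cat}
For every large $r$ there is a smooth radial function $Z$, vanishing near $\{\rho=r\}$, with $Q_r(Z,Z)<0$ and the following property. If $\int_{\rho=1}w\,\theta=0$ and $Q_r(w,Z)=0$, then $Q_r(w,w)\geq c_r\|w\|_{H^1(\cC_r)}^2$.
\end{lemma}

The proof is in Appendix A. Fix such a radius $r_0\geq 2$ with $f'(r_0)<\delta/2$. Extend $Z$ by zero, and put $R=2r_0$ and
\[
\cW=\Big\{w\in H^1(\cC_R):\int_{\rho=1}w\,\theta=0\Big\},\qquad \cW_0=\{w\in\cW:Q_{r_0}(w,Z)=0\}.
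\]
Then $\cW=\cW_0\oplus\R Z$.

For $x\in S_\ep$, we place $\cC_R$ in the dilated collar using normal coordinates at $x$ and the dilated height. The ambient metric is then $O(\ep)$-close to the Euclidean one in every $C^l$. Let $J_x(w,\nabla w)$ be the area density of the hypersurface defined by $w$. Let $J^{(2)}$ be the second order Taylor polynomial at $(0,0)$ of the Euclidean density. For a small $\delta_1>0$ set
\[
\tilde J_x=J^{(2)}+\chi\big(|(w,\nabla w)|/\delta_1\big)(J_x-J^{(2)}).
\]
Choose a radial cutoff $\chi_0$, equal to $1$ for $\rho\leq r_0$ and to $0$ for $\rho\geq3r_0/2$, and define
\[
I_x(w)=\int_{\cC_R}\chi_0\tilde J_x+\int_{\An(r_0,R)}(1-\chi_0)\big(1+L(\cdot,f+w,\nabla(f+w))\big)-|B_R(x)| .
\]
When $w$ is $C^1$-small, $I_x(w)+|B_R(x)|$ is the true area. Let $I_0$ be the corresponding functional for the Euclidean metric, with $L_0$ in place of $L$.

The Hessians of $\tilde J_x$ and $J^{(2)}$ differ by $O(\delta_1+\ep\delta_1^{-2})$. For $\rho\geq r_0$, the Hessians of $J^{(2)}$ and $L$ both dominate $c|\nabla\xi|^2$. By Lemma \ref{cat} we can therefore fix $\delta_1$ so that, for large $k$, for $I=I_x$ or $I_0$, and for all $w$,
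\begin{equation}\label{saddle}
I''(w)[\xi,\xi]\geq c\|\xi\|_{H^1}^2\quad(\xi\in\cW_0),\qquad I''(w)[Z,Z]\leq-c .
\end{equation}
Also $I''$ is bounded. For $\varphi\in H^{1/2}(\partial B_R)$ we define the \emph{neck energy}
\[
N_x(\varphi)=\min\Big\{\max_{\mu\in\R}I_x(w+\mu Z):\ w\in\cW_0,\ f+w=\varphi\text{ on }\partial B_R\Big\},
\]
and we define $N_0$ in the same way. Neither depends on the choice of normal coordinates. We denote the optimal function $w+\mu Z$ by $w_x(\varphi)$, and the $H^{1/2}$ norm by $\|\cdot\|$.

\begin{lemma}\label{neck}
The neck energies have the following properties.
\begin{itemize}
\item[(a)] $N=N_x$ and $N=N_0$ have Lipschitz derivative, and
$(N'(\varphi)-N'(\tilde\varphi))(\varphi-\tilde\varphi)\geq c\|\varphi-\tilde\varphi\|^2$.
\item[(b)] $|N_x(\varphi)-N_0(\varphi)|\lesssim\ep A(1+\|\varphi\|^2)$ and $\|N_x'(\varphi)-N_0'(\varphi)\|\lesssim\ep A(1+\|\varphi\|)$.
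\item[(c)] There is an increasing bi-Lipschitz bijection $b:\R\to\R$ with $b(1)=f(R)$ such that $N_0'(b(q))\psi=\omega q\bar\psi$. Here $\bar\psi$ is the mean of $\psi$.
\item[(d)] $\|w_x(\varphi)\|_{H^1}\lesssim\|\varphi-f(R)\|+\ep A$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{saddle} the optimal function exists and is unique. It is characterized by the vanishing of $I'$ on the elements of $\cW$ with zero trace on $\partial B_R$. Moreover $N'(\varphi)\psi$ is $I'$ applied to any extension of $\psi$ in $\cW$.

If two functions differ by $\xi+\mu Z$ with $\xi\in\cW_0$, then by \eqref{saddle} the difference of the values of $I'$ at them, applied to $\xi-\mu Z$, is at least $c(\|\xi\|_{H^1}^2+\mu^2)$. This gives (a) and the Lipschitz dependence of the optimal function on $\varphi$. By \eqref{Lbounds}, $I_x-I_0$ satisfies the bounds stated in (b), so the same inequality gives (b).

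By $O(n)$-invariance, the derivative of $N_0$ at a constant is a multiple of the mean. By (a), the multiple is an increasing bi-Lipschitz function of the constant. Finally, \eqref{first} applied to $\cC_R$ gives $I_0'(0)\xi=\omega\bar\xi(0,R)$. Hence $w=0$ is optimal for $I_0$ when $\varphi=f(R)$. This gives (c) and (d).
\end{proof}

\subsection{Radial solutions}

For $q\in\R$ let $U_q$ be the radial function on $\{\rho\geq R\}$ with
\[
U_q(R)=b(q),\qquad L_0'(\nabla U_q)=q\nabla\Gamma .
\]
Then $U_1=f$, and $U_0$ is the constant $b_0=b(0)$. For $R\leq r\leq s$,
\begin{equation}\label{U}
\begin{gathered}
U_q(s)-U_q(r)\asymp q(\Gamma(s)-\Gamma(r)),\\
U_q(s)-U_q(r)=q(\Gamma(s)-\Gamma(r))+O(|q|^3r^{4-3n}),\\
U_q(r)-U_{q'}(r)\asymp(q-q')(1+\Gamma(r)-\Gamma(R)).
\end{gathered}
\end{equation}

\section{The max-min construction}

A \emph{configuration} is a set $X=\{x_1,\dots,x_k\}\subset S_\ep$ of $k$ points with mutual distances at least $\La$. Configurations exist, since $k\La^n/|S_\ep|\asymp\ep\La^n\to0$, and they form a compact space. Let $\Omega_X=S_\ep\setminus\bigcup_jB_R(x_j)$. For $u\in H^1(\Omega_X)$ set
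\[
E_X(u)=\int_{\Omega_X}L(x,u,\nabla u)+\sum_jN_{x_j}(u|_{\partial B_R(x_j)}),\qquad \cF(X)=\min_uE_X(u).
\]
By \eqref{convex} and Lemma \ref{neck}, $E_X$ is uniformly convex. It therefore has a unique minimizer $u=u_X$, which is smooth in the interior of $\Omega_X$ and satisfies
\begin{equation}\label{EL}
\int_{\Omega_X}(L_p\cdot\nabla\psi+L_u\psi)+\sum_jN'_{x_j}(u)\psi=0\qquad\text{for all }\psi\in H^1(\Omega_X).
\end{equation}
Nearby domains $\Omega_X$ are identified by diffeomorphisms close to the identity, so $\cF$ is continuous. Hence it attains its maximum.

Put $d=\min(\La,\dist(\cdot,X))$. The proof of the theorems has two parts.

\begin{proposition}\label{max}
Let $X$ maximize $\cF$, and let $u=u_X$. For large $k$ the following hold.
\begin{itemize}
\item[(a)] The points of $X$ have mutual distances greater than $2\La$.
\item[(b)] For each fixed $r$, we have $\|u-f\|_{H^1(\An(R,r))}=o(1)$ around every $x_j$.
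\item[(c)] $|u|\lesssim\log\La$ where $d\geq3R$, and $|\nabla u|\lesssim d^{-1}+o(1)$ where $d\geq6R$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{reg}
Let $X$ maximize $\cF$. For large $k$, the graph of $u_X$ and the necks defined by the functions $w_{x_j}(u_X)$ form a free boundary solution. After the dilation is undone, it has the properties stated in Theorems \ref{main} and \ref{shape}.
\end{proposition}

Corollary \ref{cor} is the case $S\cong\mathbb S^n$ of Theorem \ref{main}.

\section{Estimates for minimizers}

In this section $X$ is any configuration and $u=u_X$. Put
\[
\Omega'=\{d\geq3R\},\qquad m=\max_{\Omega'}u,\qquad K=1+\max_{\Omega'}|u|,\qquad\tau=\ep\La^2AK .
\]
Test \eqref{EL} with $u$ times the square of a cutoff function which equals $1$ on $B_{4R}(x_j)$ and is supported in $B_{5R}(x_j)$. Since $N'(\varphi)\varphi\geq c\|\varphi\|^2-C$, this gives the first of the bounds
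\begin{equation}\label{basic}
\|u\|_{H^1(\An(R,4R))}\lesssim K\ \text{ around each }x_j,\qquad |\nabla u|\lesssim K/d\ \text{ where }d\geq2R .
\end{equation}
The second follows from (E1) and (E2).

Let $\varphi_j$ be the trace of $u$ on $\partial B_R(x_j)$. Define the \emph{flux} $q_j$ by $N_0'(\varphi_j)1=\omega q_j$, and set
\[
\vartheta_j=\osc_{\partial B_{\La/2}(x_j)}u,\qquad\eta_j=A(\La^{-\alpha}\vartheta_j+\tau),\qquad\Theta_j=m-U_{q_j}(\La/2).
\]
The next lemma says that $u$ is nearly radial near each neck. It is proved in Appendix B.

\begin{lemma}\label{struct}
Fix $j$, drop it from the notation, and let $\zeta=u-U_q$ around $x_j$.
\begin{itemize}
\item[(a)] $\|\zeta\|_{H^1(\An(R,2R))}\lesssim\eta$. For $R\leq r\leq\La/8$,
\[
\|\nabla\zeta\|_{L^2(\An(r,2r))}\lesssim r^{n/2-1}\big((r/\La)^\alpha\vartheta+\eta\big).
\]
\item[(b)] $|\zeta|\lesssim(\rho/\La)^\alpha\vartheta+\eta$ for $3R\leq\rho\leq\La/2$.
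\item[(c)] $\Theta\geq-C\eta$, and $m-u\lesssim|\Theta|+\eta$ on $\partial B_{\La/2}$. For $3R\leq\rho\leq\La/4$,
\[
m-u\geq U_q(\La/2)-U_q(\rho)+c\,\Theta-C\eta .
\]
\end{itemize}
\end{lemma}

Part (c) gives $\vartheta_j\lesssim|\Theta_j|+\eta_j$. By the definition of $\eta_j$, it follows that
\begin{equation}\label{eta}
\eta_j\lesssim A^2(\La^{-\alpha}|\Theta_j|+\tau).
\end{equation}

\begin{lemma}\label{apriori}
For every configuration the following hold.
\begin{itemize}
\item[(a)] $K\lesssim A$, $u\geq b_0-o(1)$ on $\Omega'$, and $q_j\geq-O^*(\La^{-\alpha})$. In particular $\tau=O^*(\La^{1-n})$ and $\eta_j=O^*(\La^{-\alpha})$.
\item[(b)] Fix $c_1>0$. If $k$ is large, $m\geq b_0+c_1$, and $u(y)=m$ with $y\in\Omega'$, then $\dist(y,X)\geq2\La$. Moreover $m-u+|\nabla u|\lesssim\tau$ on $B_{\La/2}(y)$.
\item[(c)] $k^{-1}\sum q_j\leq1+o(1)$. If $m\leq A/2$, then $k^{-1}\sum q_j=1+o(1)$.
\end{itemize}
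\end{lemma}

\begin{proof}
(a) Since $\vartheta_j\leq2K$, Lemma \ref{struct}(b) gives $u=U_{q_j}+O(e)$ for $3R\leq\rho\leq4R$, where $e=O^*(\La^{-\alpha})K$. Suppose $\min_{\Omega'}u\leq A/2$. By \eqref{sign} the minimum is attained on some $\partial B_{3R}(x_j)$. Then $U_{q_j}(4R)\geq U_{q_j}(3R)-Ce$, so $q_j\geq-Ce$ and $\min_{\Omega'} u\geq b_0-Ce$. In the same way, $m\geq C_1A$ would imply $m\leq b_0+Ce$. Hence $K\lesssim A+e$, and so $K\lesssim A$. Finally, for every $j$ we have $U_{q_j}(3R)\geq\min_{\Omega'}u-Ce\geq b_0-Ce$, so $q_j\geq-Ce$.

(b) Suppose $\dist(y,X)<2\La$. Then $m-u\lesssim\tau$ at some point with $3R\leq\rho\leq\La/4$ around some $x_j$. Indeed, either $y$ is such a point, or we apply Harnack's inequality to $m-u$ along a bounded number of balls of radius comparable to $\La$. By Lemma \ref{struct}(c), at this point
\[
U_{q_j}(\La/2)-U_{q_j}(\rho)+c\,\Theta_j\lesssim\eta_j .
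\]
If $q_j\geq0$, this gives $|\Theta_j|\lesssim\eta_j$, so $\eta_j=O^*(\tau)$ by \eqref{eta}. It then gives $q_j\lesssim\La^{n-2}\eta_j=O^*(\La^{-1})$. If $q_j<0$, it gives $\Theta_j\leq O^*(\La^{-\alpha})$, by (a). In both cases $m=U_{q_j}(\La/2)+\Theta_j\leq b_0+o(1)$, a contradiction. The last assertion follows from Harnack's inequality and (E2).

(c) Take $\psi=1$ in \eqref{EL}. By \eqref{eps}, $\ep\int_{S_\ep}H=\omega k$. By \eqref{Lbounds} and \eqref{basic}, $\int|T_u|=o(\ep|S_\ep|)=o(k)$. Hence
\[
\omega\sum q_j=\omega k-\ep\int_{\Omega'}P'(u/A)+o(k).
\]
By (a), $P'(u/A)\geq0$ on $\Omega'$, and it vanishes if $m\leq A/2$.
\end{proof}

\section{Maximizing configurations}

In this section $X$ maximizes $\cF$ and $u=u_X$. We prove Proposition \ref{max} by moving one neck to the point where $u$ is largest.

\subsection{Moving a neck}

Suppose that $m\geq b_0+c_1$ for a fixed $c_1>0$, and let $y$ be as in Lemma \ref{apriori}(b). Fix $j$ and write $q=q_j$. Then $X'=(X\setminus\{x_j\})\cup\{y\}$ is a configuration. Let $v=u_{X'}$, which satisfies \eqref{basic} with $K\lesssim A$.

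Put $\xi=v-u$ on $\Omega=\Omega_X\cap\Omega_{X'}$, and extend $\xi$ harmonically into the $k+1$ missing balls. Write $\bar\xi_y=\bar\xi(y,R)$ and $\bar\xi_i=\bar\xi(x_i,R)$. Abbreviate $L[u]=L(x,u,\nabla u)$ and $L'[u]\xi=L_u\xi+L_p\cdot\nabla\xi$, and set
\[
\mathfrak d=L[v]-L[u]-L'[u]\xi,\qquad
\mathcal D=\int_\Omega\mathfrak d+\sum_{i\neq j}\big(N_{x_i}(v)-N_{x_i}(u)-N_{x_i}'(u)\xi\big).
\]
By \eqref{convex} and Lemma \ref{neck}(a), each term of $\mathcal D$ is nonnegative, and
\begin{equation}\label{coer}
\mathcal D\geq c\|\xi\|_*^2,\qquad\text{where }\ \|\xi\|_*^2=\int_{S_\ep}(|\nabla\xi|^2+\ep^2\xi^2)+\sum_{i\neq j}\bar\xi_i^{\,2}.
\end{equation}

\begin{lemma}\label{move}
For every $q'$ with $|q'|\lesssim A$,
\[
\mathcal D+\omega(q'\bar\xi_y-q\bar\xi_j)+\omega q'(m-b(q'))+N_0(b(q'))-N_0(b(q))\leq O^*(\eta_j+\La^{1-n}).
\]
\end{lemma}

\begin{proof}
By maximality and \eqref{EL} with $\psi=\xi$,
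\begin{align*}
0\geq E_{X'}(v)-E_X(u)=\mathcal D&+N_y(v)-\int_{B_R(y)}(L[u]+L'[u]\xi)\\
&+\int_{B_R(x_j)}L[v]-N_{x_j}(u)-N'_{x_j}(u)\xi .
\end{align*}
By \eqref{basic}, $\xi$ has $H^1$ norm $O(A)$ on $B_{2R}(y)$ and on $B_{2R}(x_j)$. The integral over $B_R(y)$ is $O^*(\tau)$ by Lemma \ref{apriori}(b). The integral over $B_R(x_j)$ is at least $-O^*(\ep)$, since $L_0+T\geq0$.

The mean of $v$ over $\partial B_R(y)$ is $m+\bar\xi_y+O(\tau)$. So Lemma \ref{neck} and the convexity of $N_0$ give
\[
N_y(v)\geq N_0(b(q'))+\omega q'(m+\bar\xi_y-b(q'))-O^*(\tau).
\]
Finally $\|\varphi_j-b(q)\|\lesssim\eta_j$ by Lemma \ref{struct}(a). Therefore
\[
N_{x_j}(u)+N_{x_j}'(u)\xi=N_0(b(q))+\omega q\bar\xi_j+O^*(\eta_j).\qedhere
\]
\end{proof}

Fix $\iota>0$ much smaller than the injectivity radius of $S$. For $R\leq\ell\leq\iota/\ep$ and $x\in S_\ep$ we have
\begin{equation}\label{mean}
\begin{gathered}
\omega\big(\bar\xi(x,\ell)-\bar\xi(x,R)\big)=\int_{\An(R,\ell)}\rho^{1-n}\partial_\rho\xi\,dz,\\
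\bar\xi(x,\ell)^2\lesssim\ell^{-n}\int_{B_\ell}\xi^2+\ell^{2-n}\int_{B_\ell}|\nabla\xi|^2 .
\end{gathered}
\end{equation}
Taking $\ell=\iota/\ep$ gives $\bar\xi_y^{\,2}+\bar\xi_j^{\,2}\lesssim\gamma_0\|\xi\|_*^2$.

\subsection{Rough bounds}

\begin{lemma}\label{rough}
We have $b_0+c\gamma_0\leq m\leq C\gamma_0$ and $k^{-1}\sum q_j=1+o(1)$. For every $j$, we have $c\leq q_j\leq C$, and the function $\xi$ above satisfies $\|\xi\|_*^2\lesssim\gamma_0$.
\end{lemma}

\begin{proof}
Suppose $m\geq b_0+c_1$. By Lemma \ref{neck}, $N_0(b(q))\leq N_0(b_0)+Cq^2$, $N_0(b(q'))\geq N_0(b_0)$ and $b(q')\leq b_0+C|q'|$. So Lemma \ref{move}, \eqref{coer} and the bound on $\bar\xi_y,\bar\xi_j$ give
\begin{equation}\label{crude}
c\|\xi\|_*^2+\omega q'(m-b_0)\leq C\gamma_0(q_j^2+q'^2)+O^*(\La^{-\alpha})\qquad(0\leq q'\lesssim A).
\end{equation}
Choosing $q'$ to be a small multiple of $(m-b_0)/\gamma_0$, we get
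\begin{equation}\label{crude2}
m-b_0\lesssim\gamma_0|q_j|+o(1)\qquad\text{for every }j .
\end{equation}

By Lemma \ref{apriori}, $|q_j|\leq2$ for some $j$. Hence $m\lesssim\gamma_0$, by \eqref{crude2} if $m\geq b_0+1$ and trivially otherwise. Thus $m\leq A/2$, and the average of the $q_j$ is $1+o(1)$. Lemma \ref{struct}(c) gives $m\geq U_{q_j}(\La/2)-o(1)$ for all $j$. By \eqref{U} this shows that $q_j\leq C$. Applied to a flux which is at least $\frac12$, it shows that $m\geq b_0+c\gamma_0$. Now \eqref{crude2} applies and gives $|q_j|\geq c$, so $q_j\geq c$ by Lemma \ref{apriori}(a). The last assertion is \eqref{crude} with $q'=0$.
\end{proof}

From now on let $\ell=\iota/\ep$ if $n\geq3$, and $\ell=DA^2$ if $n=2$. In both cases $\Gamma(\ell)-\Gamma(D)=o(\gamma)$ and $\ell^{2-n}=o(\gamma)$.

\begin{lemma}\label{screen}
$\bar\xi(x,\ell)=o(\gamma)$ for every $x\in S_\ep$.
\end{lemma}

\begin{proof}
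For $n\geq3$, \eqref{mean} and Lemma \ref{rough} give $|\bar\xi(x,\ell)|\lesssim\ep^{(n-2)/2}=o(\gamma)$.

Let $n=2$ and $\ell_0=DA$. We claim that every ball of radius $\ell_0$ meets $X$. Otherwise, by \eqref{sign}, $u+c\ep\rho^2$ would be a supersolution on the concentric ball of radius $\ell_0/2$. That would force $m-\min_{\Omega'}u\gtrsim\ep\ell_0^2=A^2$, which is false.

Therefore $S_\ep$ is covered, with bounded overlap, by balls of radius $C\ell_0$ centered at points $x_i$ with $i\neq j$. On each of them the two-dimensional Poincar\'e inequality gives $\int\xi^2\lesssim\ell_0^2\big(\bar\xi_i^{\,2}+\log\ell_0\int|\nabla\xi|^2\big)$. Hence $\int_{S_\ep}\xi^2\lesssim\ell^2\|\xi\|_*^2$. Now \eqref{mean} gives $|\bar\xi(x,\ell)|\lesssim\|\xi\|_*\lesssim\gamma^{1/2}=o(\gamma)$.
\end{proof}

\subsection{The sharp upper bound}

\begin{lemma}\label{upper}
For every $j$ we have $m\leq U_{q_j}(D)+o(\gamma)$. Moreover $|\Theta_j|+\vartheta_j\lesssim\gamma$ and $\eta_j=O^*(\La^{-\alpha}\gamma)$.
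\end{lemma}

\begin{proof}
Take $q'=q=q_j$ in Lemma \ref{move}. This gives
\begin{equation}\label{s0}
\omega q(m-b(q))\leq\omega q(\bar\xi_j-\bar\xi_y)-\int_\Omega\mathfrak d+O^*(\eta_j)+o(\gamma).
\end{equation}
We estimate the right side by convex duality.

\emph{Step 1: the test field.} Let $\psi_x=(\Gamma(\ell)-\Gamma(\max(\rho,R)))_+$, where $\rho$ is the distance to $x$. Put $\sigma=q(\nabla\psi_{x_j}-\nabla\psi_y)$. The metric is $\delta_{ij}+O(\ep^2\rho^2)$, so \eqref{mean} gives, for any $h\in H^1(S_\ep)$,
\begin{equation}\label{green}
\int_{S_\ep}\nabla\psi_x\cdot\nabla h=\omega\big(\bar h(x,R)-\bar h(x,\ell)\big)+O(\ep^{1/2}\|\nabla h\|_{L^2}).
\end{equation}
Note that $\ep^{1/2}\leq\La^{1-n}$. The centers of the $k+1$ missing balls are $\La$-separated, so the $L^2$ norm of $\sigma$ on their union is $O^*(\La^{1-n})$. With Lemmas \ref{rough} and \ref{screen} we obtain
\begin{equation}\label{s1}
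\omega q(\bar\xi_j-\bar\xi_y)=\int_\Omega\sigma\cdot\nabla\xi+o(\gamma).
\end{equation}

Next apply \eqref{green} to $h=\psi_{x_j}$ and $h=\psi_y$. These functions are nonnegative, and their means over spheres of radius $\ell$ are $O(\ell^{2-n})$. Thus $\int\nabla\psi_y\cdot\nabla\psi_{x_j}\geq-o(\gamma)$, and
\begin{equation}\label{s2}
\tfrac12\int_\Omega|\sigma|^2\leq\omega q^2(\Gamma(\ell)-\Gamma(R))+o(\gamma).
\end{equation}

Let $\Omega_1$ be the union of the two annuli $\An(R,\La/4)$ around $x_j$ and $y$.

\emph{Step 2: the region $\Omega\setminus\Omega_1$.} We claim that
\[
\sigma\cdot\nabla\xi-\mathfrak d\leq\tfrac12|\sigma|^2+C(|\nabla u|+|\sigma|+\ep A)|\sigma|^2 .
\]
If $|\nabla\xi|\geq3|\sigma|$, the left side is nonpositive by \eqref{convex}. Otherwise $|p|\leq|\nabla u|+3|\sigma|$ on the segment from $\nabla u$ to $\nabla v$, and the claim follows from the first inequality in \eqref{convex}.

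By \eqref{basic}, the mean of $|\nabla u|$ over any ball of radius $\La/8$ is $O(A/\La)$. Also $|\sigma|\lesssim\dist(\cdot,\{x_j,y\})^{1-n}$, and $\sigma=0$ where this distance exceeds $\ell$. So the last term in the claim has integral $O^*(\La^{1-n})$ over $\Omega\setminus\Omega_1$.

\emph{Step 3: the region $\Omega_1$.} The contribution of $W$ to $\mathfrak d$ is nonnegative. By \eqref{Lbounds} and \eqref{basic}, the contribution of $T$ has integral $O^*(\ep\La^{n-2})=o(\gamma)$. Let $L_0^*$ be the Legendre transform of $L_0$. By Fenchel's inequality, the contribution of $L_0$ is at least $\sigma\cdot\nabla\xi-\Psi(\nabla u,\sigma)$, where
\[
\Psi(p,\sigma)=L_0^*(L_0'(p)+\sigma)-L_0^*(L_0'(p))-p\cdot\sigma .
\]
Put $\tilde\Psi=\Psi-\frac12|\sigma|^2$. Then
\[
\tilde\Psi(p,\sigma)=\int_0^1(1-s)\,(D^2L_0^*-I)(L_0'(p)+s\sigma)[\sigma,\sigma]\,ds .
\]
Since $D^2L_0^*-I$ is Lipschitz and vanishes at $0$,
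\[
|\tilde\Psi(p,\sigma)-\tilde\Psi(p_0,\sigma_0)|\lesssim|p-p_0||\sigma|^2+|\sigma-\sigma_0|(|\sigma|+|\sigma_0|+|p_0|)^2 .
\]
We use $(p_0,\sigma_0)=(\nabla U_q,-q\nabla\Gamma)$ around $x_j$, and $(p_0,\sigma_0)=(0,q\nabla\Gamma)$ around $y$. In both cases $|\sigma-\sigma_0|\lesssim\La^{1-n}$ and $|\sigma|+|\sigma_0|+|p_0|\lesssim\rho^{1-n}$.

Summing Lemma \ref{struct}(a) over dyadic annuli gives $\int|\nabla\zeta|\rho^{2-2n}=O^*(\eta_j)$ around $x_j$. Around $y$ we have $|\nabla u|\lesssim\tau$. So replacing $(\nabla u,\sigma)$ by $(p_0,\sigma_0)$ in $\int_{\Omega_1}\tilde\Psi$ costs $O^*(\eta_j+\La^{1-n})$.

By the definition of $U_q$,
\[
\Psi(\nabla U_q,-q\nabla\Gamma)+\Psi(0,q\nabla\Gamma)=L_0(\nabla U_q)+L_0^*(q\nabla\Gamma)=q\nabla\Gamma\cdot\nabla U_q .
\]
Hence
\begin{equation}\label{s3}
\int_{\Omega_1}\tilde\Psi(\nabla u,\sigma)=\omega q\big(U_q(\La/4)-b(q)\big)-\omega q^2\big(\Gamma(\La/4)-\Gamma(R)\big)+O^*(\eta_j)+o(\gamma).
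\end{equation}

\emph{Step 4: conclusion.} By \eqref{s0}, \eqref{s1} and Steps 2 and 3, $\omega q(m-b(q))$ is at most the sum of the right sides of \eqref{s2} and \eqref{s3}, up to $O^*(\eta_j)+o(\gamma)$. Dividing by $\omega q\geq c$ and using \eqref{U}, we get
\begin{align*}
m&\leq U_q(\La/4)+q(\Gamma(\ell)-\Gamma(\La/4))+O^*(\eta_j)+o(\gamma)\\
&=U_q(D)+O^*(\eta_j)+o(\gamma).
\end{align*}
So $-C\eta_j\leq\Theta_j\leq C\gamma+O^*(\eta_j)$. By \eqref{eta} this gives $|\Theta_j|\lesssim\gamma$, and then $\eta_j=O^*(\La^{-\alpha}\gamma)$ and $\vartheta_j\lesssim\gamma$. In particular $O^*(\eta_j)=o(\gamma)$.
\end{proof}

\subsection{Separation of the necks}

The lower bound for $m$ has an extra term, which records the repulsion of the necks.

\begin{lemma}\label{lower}
For every $j$,
\[
m\geq U_{q_j}(D)+c\sum_{i\neq j}\big(\Gamma(D)-\Gamma(\dist(x_i,x_j))\big)_+-o(\gamma).
\]
\end{lemma}

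\begin{proof}
By Lemmas \ref{struct} and \ref{upper}, $m-u\lesssim\gamma$ where $\La/4\leq d\leq\La/2$. By the minimum principle \eqref{sign}, the same holds wherever $d\geq\La/4$. Also $|u-U_{q_i}|\lesssim\gamma$ on $\An(3R,\La/2)$ around each $x_i$. Now (E2) and \eqref{basic} give
\begin{equation}\label{decay}
|\nabla u|\lesssim A\,d^{\,1-n}\quad\text{on }\Omega'.
\end{equation}

Work in normal coordinates at $x_j$, and test \eqref{EL} with
\[
\psi=\big(\Gamma(D)-\Gamma(\max(\rho,\La^{1/2}))\big)_+ .
\]
Let $\tilde u$ be equal to $u$ on $\Omega'$ and harmonic in the balls $B_{3R}(x_i)$. Then $\tilde u\leq m$. We replace $\int L_p\cdot\nabla\psi$ by the Euclidean integral $\int\nabla\tilde u\cdot\nabla\psi\,dz$, which equals $\omega$ times the mean of $\tilde u$ on $\{\rho=\La^{1/2}\}$ minus its mean on $\{\rho=D\}$.

The error is at most $\int e\,|\nabla\psi|$. Here $e\lesssim|\nabla u|^3+\ep A|\nabla u|$ on $\Omega'$, and $\int e=O^*(1)$ on each $B_{3R}(x_i)$. By \eqref{decay}, the annulus $\An(\La^{1/2},\La/2)$ contributes $O^*(\La^{2-3n/2})$. Also by \eqref{decay}, $\int e=O^*(1)$ on every ball of radius $\La/8$. So the region $\{\rho\geq\La/2\}$ contributes
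\[
O^*\Big(\La^{-n}\int_{B_{2D}}\rho^{1-n}dz\Big)=O^*(\La^{-n}D)=O^*(\La^{2-n-1/n}).
\]
Both contributions are $o(\gamma)$.

Next, $\int_{\Omega'}L_u\psi=O(\ep D^2)=O(D^{2-n})=o(\gamma)$. The remaining terms of \eqref{EL} at $x_i$ add up to
\[
(\omega q_i+O^*(\ep))\psi(x_i)+O^*\big(\sup\nolimits_{B_{3R}(x_i)}|\nabla\psi|\big).
\]
The sum over $i$ of the last terms is again $O^*(\La^{-n}D)$.

Finally, by Lemmas \ref{struct}(b) and \ref{upper}, the mean of $u$ on $\{\rho=\La^{1/2}\}$ is $U_{q_j}(\La^{1/2})+o(\gamma)$. Since $q_i\geq c$, we arrive at
\[
m\geq U_{q_j}(\La^{1/2})+q_j\big(\Gamma(D)-\Gamma(\La^{1/2})\big)+c\sum_{i\neq j}\psi(x_i)-o(\gamma).
\]
By \eqref{U}, the first two terms add up to $U_{q_j}(D)+O(\La^{2-3n/2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{max}]
Since $\Gamma(D)-\Gamma(2\La)\geq c\gamma$, Lemmas \ref{upper} and \ref{lower} give (a). They also give $U_{q_j}(D)=m+o(\gamma)$ for all $j$. By \eqref{U}, the fluxes therefore agree up to $o(1)$. Their average is $1+o(1)$, so $q_j=1+o(1)$ for all $j$. Since $U_1=f$, Lemma \ref{struct}(a) gives (b).

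The bound on $|u|$ in (c) follows from Lemmas \ref{apriori} and \ref{rough}. For $6R\leq d\leq\La/4$, Lemma \ref{struct}(b) and (E2) give $|\nabla u|\lesssim d^{-1}+O^*(\La^{-\alpha})$. For larger $d$ we use \eqref{basic}.
\end{proof}

\section{Regularity and the free boundary condition}

We now prove Proposition \ref{reg}. Let $X$ maximize $\cF$, let $u=u_X$, and put $w_j=w_{x_j}(u)$.

\subsection{Removing the truncation}

The tuple $(u,w_1,\dots,w_k)$ is critical for $\int_{\Omega_X}L+\sum I_{x_j}$ under all variations $(\psi,\xi_1,\dots,\xi_k)$ with $\xi_j\in\cW$ and matching traces. The space $\cW$ has codimension $n$. So there are $\lambda_j\in\R^n$ such that, for unconstrained $\xi_j$, the first variation equals
\begin{equation}\label{mult}
\sum_j\int_{\mathbb S^{n-1}}\xi_j\;\lambda_j\cdot\theta\,d\theta .
\end{equation}
By Proposition \ref{max}(b) and Lemma \ref{neck}(d), $\|w_j\|_{H^1}=o(1)$. Hence $\lambda_j=o(1)$.

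Fix $r>R$. The function equal to $w_j$ on $\cC_R$ and to $u-f$ on $\An(R,2r)$ solves a single equation of the type (E3), with conormal data $\lambda_j\cdot\theta$ on the waist. It tends to $0$ in $H^1$. By (E3) and interpolation, it tends to $0$ smoothly on $\cC_r$, uniformly in $j$. Taking $r$ large and using Proposition \ref{max}(c), we find that for large $k$
\[
|u|<A/2,\qquad |\nabla u|<\delta,\qquad \|w_j\|_{C^1}=o(1).
\]
So no truncation is active, and this remains true under small smooth perturbations.

Let $\Sigma$ be the union of the graph of $u$ and the $k$ necks. It is a smooth embedded hypersurface, diffeomorphic to $S$ minus $k$ balls, and its area is $|S_\ep|+\cF(X)$. By \eqref{mult} it is minimal.

By \eqref{sign}, $u$ attains its minimum over $\Omega_X$ on some $\partial B_R(x_j)$. There $u=f(R)+o(1)>0$. Each neck is $C^1$-close to $\cC_R$, and its inner boundary $\partial_j\Sigma$ lies in $\{t=0\}$. Hence $\Sigma$ lies in $M$ and is properly embedded. Comparing \eqref{mult} with \eqref{first}, we obtain
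\begin{equation}\label{angle}
\langle\nu,V\rangle\,d\mathcal H^{n-1}=\lambda_j\cdot\theta\,d\theta\qquad\text{on }\partial_j\Sigma .
\end{equation}

\subsection{Orthogonality}

Fix $j$ and a unit vector $e\in T_{x_j}S_\ep$. Move $x_j$ along the geodesic $x_j(s)$ with velocity $e$, and transport its frame in parallel. By Proposition \ref{max}(a), this gives configurations $X_s$ for small $s$ of either sign.

Choose diffeomorphisms $\Phi_s$ of $S_\ep$, smooth in $s$ and supported in $B_{4R}(x_j)$, with $\Phi_0=\mathrm{id}$. We require that on $B_{2R}$ they carry normal coordinates at $x_j$ to those at $x_j(s)$. Their velocity $Y$ at $s=0$ equals $e+o(1)$ on $B_{2R}$.

Write $w_i=w_i^0+\mu_iZ$ with $w_i^0\in\cW_0$. On the Hilbert space of tuples $(\hat u,\hat w_1,\dots,\hat w_k)$ with $\hat w_i\in\cW_0$, subject to the affine condition that the traces match, define
\[
\mathcal E_s=\int_{\Omega_{X_s}}L[\hat u\circ\Phi_s^{-1}]+\sum_iI_{x_i(s)}(\hat w_i+\mu_iZ).
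\]
Here the numbers $\mu_i$ are frozen. The neck energy involves a maximum over $\mu$, so $\cF(X_s)\geq\min\mathcal E_s$.

For fixed $k$, the functionals $\mathcal E_s$ are uniformly convex by \eqref{convex} and \eqref{saddle}. The smooth tuple $\mathbf u=(u,w_1^0,\dots,w_k^0)$ is critical for $\mathcal E_0$, so $\|\mathcal E_s'(\mathbf u)\|=O(s)$. Therefore
\[
\mathcal E_0(\mathbf u)=\cF(X)\geq\cF(X_s)\geq\mathcal E_s(\mathbf u)-O(s^2).
\]
It follows that $\frac{d}{ds}\mathcal E_s(\mathbf u)=0$ at $s=0$. But $|S_\ep|+\mathcal E_s(\mathbf u)$ is the area of $(\Phi_s\times\mathrm{id})(\Sigma)$. By \eqref{first}, $\int_{\partial_j\Sigma}\langle\nu,Y\rangle=0$.

Along $\partial_j\Sigma$, the component of $\nu$ tangent to $S$ is a multiple of the unit normal of $\partial_j\Sigma$ in $S$. This normal is $\theta+o(1)$, while $V=-\theta$. Hence $\langle\nu,Y\rangle=-\langle\nu,V\rangle(\theta\cdot e+o(1))$, and \eqref{angle} gives
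\[
\int_{\mathbb S^{n-1}}(\lambda_j\cdot\theta)(e\cdot\theta+o(1))\,d\theta=0 .
\]
Taking $e$ parallel to $\lambda_j$ shows that $\lambda_j=0$ for large $k$. By \eqref{angle}, $\nu\perp S$. This proves Theorem \ref{main}.

\subsection{Convergence}

Return to the original metric, and call the hypersurface $\Sigma_k$. The convergence of its necks was shown above. For fixed large $r$, the part of $\Sigma_k$ over the balls of radius $r\ep$ around the necks has area $O(k\ep^n)=O(\ep)$. By Proposition \ref{max}(c), the rest is a graph of height $O(\ep A)$ and slope $O(1/r)+o(1)$. Letting $k\to\infty$ and then $r\to\infty$ shows that $\Sigma_k\to S$ as varifolds. Proposition \ref{nec} now gives the last assertion of Theorem \ref{shape}. \qed

\appendix

\section{Proof of Lemma \ref{cat}}

Let $s$ be arclength along the profile curve of $\cC$, measured from the waist. Then $t_s=\rho^{1-n}$, and a unit normal is $\mathbf n=(-t_s\theta,\rho_s)$. Put $\phi=w\langle V,\mathbf n\rangle$. If $w$ vanishes near $\{\rho=r\}$, then
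\[
Q_r(w,w)=\int_{\cC_r}|\nabla\phi|^2-|\mathrm{II}|^2\phi^2 .
\]
So the natural condition at the waist is $\phi_s=0$. For $\rho\geq2$ the integrand of $Q_r$ is a positive definite form in $\nabla w$, and for radial $w$ the natural condition at $\rho=r$ is $w_s=0$.

The form $Q_r$ satisfies G\aa rding's inequality. By Rellich's theorem it therefore suffices to prove strict positivity. Since $Q_r$ is $O(n)$-invariant, we can treat each degree of spherical harmonics separately.

Vertical translation gives the Jacobi field $\phi=\rho_s$. The corresponding function $w_*$ is positive in the interior, zero on the waist, and constant for $\rho\geq2$. It is thus the ground state, with eigenvalue $0$, for the Dirichlet condition at the waist and the natural condition at $\rho=r$. Consequently:
\begin{itemize}
\item[($*$)] $Q_r\geq0$ on functions vanishing on the waist, with equality only on $\R w_*$.
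\end{itemize}

\emph{Degree $0$.} By ($*$) the index is at most one. Dilation gives the Jacobi field $t\rho_s-\rho^{2-n}$. It satisfies $\phi_s=0$ at the waist, equals $-1$ there, and is positive for large $\rho$. Once $r$ exceeds its first zero, strict domain monotonicity of eigenvalues provides $Z$.

A radial element of the kernel satisfies $w_s=0$ at $\rho=r$, so it is a multiple of $w_*$. But $w_*$ violates the natural condition at the waist, since $\rho_{ss}(0)=n-1$. So $Q_r$ is nondegenerate of index one on radial functions. Hence it is positive on the $Q_r$-orthogonal complement of $Z$.

\emph{Degree $1$.} The constraint says that $w$ vanishes on the waist, and ($*$) applies.

\emph{Degree at least $2$.} Horizontal translations give the Jacobi fields $\rho^{1-n}\theta_i$. Their radial factor is positive and has zero derivative at the waist. So the form $Q$ on all of $\cC$ is nonnegative on compactly supported functions of degree $1$. The next eigenvalue of $\mathbb S^{n-1}$ is larger by $n+1$. For compactly supported $w$ containing only degrees $\geq2$, we get
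\begin{equation}\label{hardy}
Q(w,w)\geq(n+1)\int_{\cC}\phi^2\rho^{-2}.
\end{equation}

Suppose there were $r_i\to\infty$ and nonzero $w_i$ containing only degrees $\geq2$, with $Q_{r_i}(w_i,w_i)\leq0$. They cannot vanish identically on $\cC_2$, so we normalize $\|w_i\|_{L^2(\cC_2)}=1$. Then $\int|\nabla w_i|^2$ is bounded. A subsequence converges weakly in $H^1_{loc}$ to some $w\neq0$ with $\int|\nabla w|^2<\infty$ and $Q(w,w)\leq0$. Since $w$ has mean zero on spheres, $\int w^2\rho^{-2}<\infty$. Cutting off at infinity then shows that \eqref{hardy} holds for $w$, a contradiction. \qed

\section{Proof of Lemma \ref{struct}}

We use normal coordinates at $x_j$ and Lebesgue measure. Let
\[
a=\int_0^1D^2L_0(\nabla U_q+s\nabla\zeta)\,ds,\qquad \mathfrak b=N_0'(\varphi)-N_0'(b(q)).
\]
Then $\frac12\leq a\leq2$. By the definition of $q$ and Lemma \ref{neck},
\[
\mathfrak b(1)=0,\qquad\mathfrak b(\zeta)\geq c\|\varphi-b(q)\|^2,\qquad\|\mathfrak b\|\lesssim\|\varphi-b(q)\| .
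\]
Subtract the weak equation of $U_q$ from \eqref{EL}. For $\psi$ vanishing on $\partial B_{\La/2}$ we get
\begin{equation}\label{lin}
\int_{\An(R,\La/2)}a\nabla\zeta\cdot\nabla\psi+\mathfrak b(\psi)=\int_{\An(R,\La/2)}(\mathbf F\cdot\nabla\psi+h\psi)+\mathfrak r(\psi).
\end{equation}
Here $|\mathbf F|\lesssim\ep A|\nabla u|$ and $|h|\lesssim\ep(1+|u|)$, and $\mathfrak r$ is a functional of the trace on $\partial B_R$ with norm $O(\ep AK)$. By \eqref{basic}, $\mathbf F$ and $h$ are $O(\ep AK)$, in $L^2$ on $\An(R,2R)$ and pointwise outside it. Put $e=\|\zeta\|_{H^1(\An(R,2R))}$.

\emph{Step 1.} Fix $r\geq2R$, independent of $k$. Let $\zeta_r$ be the mean of $\zeta$ on $\An(r,2r)$. Test \eqref{lin} with $\chi(\rho/r)^2(\zeta-\zeta_r)$. Since $\mathfrak b(1)=0$, the boundary term is $\mathfrak b(\zeta)$. Poincar\'e's inequality gives
\begin{equation}\label{cacc}
e^2\leq C\int_{\An(r,2r)}|\nabla\zeta|^2+C_r\tau^2,
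\end{equation}
where $C$ does not depend on $r$.

\emph{Step 2.} Extend $\zeta$ harmonically into $B_R$, and set $a=I$ there. Then \eqref{lin} takes the form
\[
\int_{B_{\La/2}}a\nabla\zeta\cdot\nabla\psi=\mathfrak s(\psi)+\int_{B_{\La/2}}(\mathbf F_1\cdot\nabla\psi+h_1\psi).
\]
Here $|\mathbf F_1|+|h_1|\lesssim\ep AK$ pointwise, and $\mathfrak s$ collects the terms supported in $B_{2R}$. Because $\mathfrak b(1)=0$, we have $\mathfrak s(1)=O(\ep AK)$. After moving a multiple of $\int_{B_{2R}}\psi$ into the $h_1$ term, we may assume $\mathfrak s(1)=0$. Then $|\mathfrak s(\psi)|\lesssim(e+\tau)\|\nabla\psi\|_{L^2(B_{2R})}$.

Write $\zeta=\zeta_0+\zeta_1$, where $\zeta_1\in H^1_0(B_{\La/2})$ solves the equation with right side $\mathfrak s$. Then $\|\nabla\zeta_1\|_{L^2}\lesssim e+\tau$. The function $\zeta_0$ solves the equation with data $\mathbf F_1,h_1$ in the whole ball, and its boundary values have oscillation $\vartheta$. By (E1) and Caccioppoli's inequality,
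\begin{equation}\label{hold}
\osc_{B_r}\zeta_0\lesssim(r/\La)^\alpha\vartheta+\tau,\qquad\|\nabla\zeta_0\|_{L^2(B_{r/2})}\lesssim r^{n/2-1}\big((r/\La)^\alpha\vartheta+\tau\big)
\end{equation}
for $r\leq\La/2$.

\emph{Step 3.} Sum \eqref{cacc} over $r=2R,4R,\dots,2^lR$, as in the hole-filling technique. This gives
\[
l\,e^2\leq C\int_{B_{2^{l+1}R}}|\nabla\zeta|^2+C_l\tau^2\leq C'e^2+C_l'(\La^{-\alpha}\vartheta+\tau)^2,
\]
with $C'$ independent of $l$. Fixing $l>2C'$ yields $e\lesssim\La^{-\alpha}\vartheta+\tau$. Together with \eqref{hold}, this proves (a).

\emph{Step 4.} We have $\|\zeta_1\|_{L^2(B_{4R})}\lesssim A\|\nabla\zeta_1\|_{L^2}\lesssim\eta$. This is Sobolev's inequality if $n\geq3$, and it holds for $n=2$ because $A\geq\log\La$. Outside $B_{2R}$, $\zeta_1$ solves the homogeneous equation. By (E1), $|\zeta_1|\lesssim\eta$ for $\rho\geq3R$. Also $\|\zeta_0\|_{L^2(B_{2R})}\lesssim\eta$, so $|\zeta_0(0)|\lesssim\eta$ by \eqref{hold}. Now \eqref{hold} gives (b).

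For (c), let $G$ solve $\dv(a\nabla G)=0$ in $B_{\La/2}$ with boundary values $\Theta-\zeta_0=m-u\geq0$. Then
\[
G\geq0,\qquad G=\Theta-\zeta_0+O(\tau),\qquad G(0)=\Theta+O(\eta).
\]
Hence $\Theta\geq-C\eta$. By Harnack's inequality, $G\geq c\,\Theta-C\eta$ on $B_{\La/4}$. Since
\[
m-u=U_q(\La/2)-U_q(\rho)+\Theta-\zeta ,
\]
this is the last inequality in (c). Finally, the minimum of $m-u$ on $\partial B_{\La/2}$ is at most $G(0)$. Harnack's inequality for $m-u$ on $\An(\La/4,3\La/4)$ then shows that its maximum on that sphere is $O(|\Theta|+\eta)$. \qed

\end{document}
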